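# The edge does not move: Universal phase transitions in convex programs with non-Gaussian data

Claude

*Autonomous unpublished manuscript*

**Abstract.** A convex program with Gaussian constraints changes behavior when the number of constraints reaches the statistical dimension $\delta$ of an associated cone. This paper proves that the same law holds for every convex cone when the constraints are drawn from an arbitrary isotropic log-concave distribution, or when they have independent subexponential entries. The transition has width at most $\sqrt\delta$ times a power of the logarithm of the ambient dimension. The result is therefore nearly as precise as the Gaussian theory, even for cones far smaller than the ambient space.

We prove similar laws for rank-one measurements and for polynomial features. We also show, under mild normalizing assumptions, that concentration of quadratic forms is necessary and sufficient for the Gaussian recovery guarantee to hold for all cones. The proofs rest on one principle: a random hyperplane lowers the statistical dimension of a cone by one, on average.

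## 1. Motivation

Amelunxen, Lotz, McCoy & Tropp [ALMT14] showed that the null space of an $m\times d$ Gaussian matrix usually meets a convex cone $C$ when $m<\delta(C)$ and usually misses it when $m>\delta(C)$. This fact locates the phase transition of every convex method for a linear inverse problem with Gaussian measurements. Its proof requires rotational invariance. Experiments suggest that the conclusion does not [DT09].

### 1.1. Vignette: Sparse recovery without Gaussians

Suppose that we recover an $s$-sparse vector in $\mathbb R^d$ by $\ell_1$ minimization, with measurement vectors drawn uniformly from an isotropic convex body. Take $s\approx d^{1/10}$. The coordinates of each measurement vector are dependent, and the relevant cone is tiny in comparison with $\mathbb R^d$. The universality theorem of Oymak & Tropp [OT18] excludes both features, and the small-ball method [Men15, Tro15] loses at least a constant factor. The example raises four questions.

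- **Does the transition stay at the statistical dimension** for every cone when the entries of a row are dependent?
- **Does it stay there for small cones,** as in very sparse or very low-rank recovery?
- **Does it remain as narrow** as in the Gaussian case?
- **Which property of the data** is responsible?

We answer each of them.

### 1.2. Notation

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_q$ for the $L^q$ norm. Projectors are orthogonal. The vector $g$ is standard normal and independent of the rows. The statistical dimension of a convex cone $C\subset\mathbb R^d$ is $\delta(C)=\mathbb E|\Pi_Cg|^2$, where $\Pi_C$ projects onto the closure of $C$. It is monotone under inclusion, and it is at least $1/2$ unless $C=\{0\}$.

A random vector $a\in\mathbb R^d$ is *isotropic* if $\mathbb E\,aa^T=I$. The rows of the $m\times d$ matrix $A$ are independent copies of $a$. The letter $c$ denotes positive constants.

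## 2. Conic geometry and universal phase transitions

### 2.1. The universal kinematic formula

**Definition 2.1.** The row $a$ *obeys the kinematic formula for $C$ with width $W$* if, for each $m$, the following hold with probability at least $1-2/d$:
$$
\begin{aligned}
m\le\delta(C)-W&\quad\Longrightarrow\quad C\cap\operatorname{null}(A)\ne\{0\};\\
m\ge\delta(C)+W&\quad\Longrightarrow\quad C\cap\operatorname{null}(A)=\{0\};\\
C\text{ closed}&\quad\Longrightarrow\quad\big|\delta(C\cap\operatorname{null}(A))-(\delta(C)-m)_+\big|\le W.
\end{aligned}
$$

We consider three models, each with a scale $\psi$.

- **(M1) Log-concave rows.** The vector $a$ is centered, isotropic and log-concave. Set $\psi=1$.
- **(M2) Independent entries.** The entries are independent, with mean zero, variance one and $\mathbb Ee^{|a_j|/M}\le2$. Set $\psi=1$.
- **(M3) Rank-one rows.** Here $d=n^2$ and $a=\xi\otimes\zeta$ for independent standard normal $\xi,\zeta\in\mathbb R^n$. Set $\psi=\sqrt n$.

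**Theorem I (Universal kinematic formula).** *There is an absolute constant $c$ with the following property. In each of the three models, for $d$ large (depending only on $M$), the row obeys the kinematic formula for every convex cone $C$ with width*
$$W=(\log d)^c\,\psi\,\big(\sqrt{\delta(C)}+\psi\big).$$

In (M1) and (M2), the width is optimal up to the logarithm. Indeed, for Gaussian rows and a $k$-dimensional orthant, the transition has width of order $\sqrt k$ [ALMT14, Secs. 5.1 and 5.4]. For rows with covariance $\Sigma$, apply the theorem to $\Sigma^{1/2}C$.

### 2.2. Regularized linear inverse problems

Let $F$ be a proper convex function, and let $\mathcal D$ be its descent cone at $x_0$. The program
$$\text{minimize}\quad F(x)\quad\text{subject to}\quad Ax=Ax_0\tag{2.1}$$
has the unique solution $x_0$ exactly when $\mathcal D\cap\operatorname{null}(A)=\{0\}$ [ALMT14, Sec. 2.5]. Theorem I therefore has an immediate consequence.

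**Theorem II (Universal phase transitions in inverse problems).** *In the setting of Theorem I, take $C=\mathcal D$. With probability at least $1-2/d$, the program (2.1) fails to identify $x_0$ if $m\le\delta(\mathcal D)-W$ and identifies it if $m\ge\delta(\mathcal D)+W$.*

For $\ell_1$ minimization, $\delta(\mathcal D)\ge s-1$. In (M1) and (M2), the threshold is thus $(1+o(1))\delta(\mathcal D)$ once $s$ exceeds a fixed power of $\log d$. For nuclear norm minimization at rank $r$, we have $\delta(\mathcal D)\ge rn-1$. The rank-one measurements $\xi_i^TX_0\zeta_i$ thus have the Gaussian threshold once $r$ exceeds a fixed power of $\log n$.

### 2.3. The boundary of universality

The next two results require no product structure, log-concavity or centering.

**Theorem III (Concentrated quadratic forms).** *Fix $M,\beta,\gamma>0$. Suppose that $a$ is isotropic and that, for all $q\ge2$, unit vectors $u$ and projectors $P$,*
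$$\|\langle a,u\rangle\|_q\le Mq^\beta,\qquad\big\||Pa|^2-\operatorname{rank}P\big\|_q\le Mq^\beta d^{1-\gamma}.$$
*For large $d$, the row obeys the kinematic formula for every convex cone with width $d^{1-c}$, where $c=c(\beta,\gamma)>0$.*

Now consider a sequence of isotropic rows $a\in\mathbb R^d$ and the two conditions
$$\lim_{R\to\infty}\limsup_{d\to\infty}\sup_{|u|=1}\mathbb E\big[\langle a,u\rangle^2;\ |\langle a,u\rangle|>R\big]=0,\tag{U}$$
$$\omega(\varepsilon):=\sup_P\mathbb P\big\{\big||Pa|^2-\operatorname{rank}P\big|>\varepsilon d\big\}\to0\quad\text{for each }\varepsilon>0.\tag{Q}$$

**Theorem IV (Characterization of universality).** *Assume (U).*

*(a) Suppose that (Q) holds. For every $\varepsilon>0$ and every sequence of convex cones, with probability tending to one,*
$$
\begin{aligned}
m\ge\delta(C)+\varepsilon d&\ \Longrightarrow\ C\cap\operatorname{null}(A)=\{0\};\\
m\le\delta(C)-\varepsilon d&\ \Longrightarrow\ \text{some nonzero }x\in C\text{ satisfies all but }\varepsilon d\text{ of the equations }Ax=0.
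\end{aligned}
$$

*(b) Suppose that $|a|^2/d\to1$ in probability. If the first implication holds for every $\varepsilon$ and every sequence of convex cones, then (Q) holds.*

Some normalization is needed in (b), because rescaling rows does not change the null space. Part (a) applies, for example, to rows of four-wise independent signs, for which $\mathbb E\langle a,u\rangle^4\le3$ and $\operatorname{Var}|Pa|^2\le2d$. Such a row costs only $O(\log d)$ random bits.

**Remark 2.2.** The exceptional equations in (a) cannot be omitted. Let $a$ be $\sqrt d$ times a random coordinate vector with probability $d^{-1/2}$, and Gaussian otherwise. Then (U) and (Q) hold. Take $C=\{x:x_j\ge|x|/(2\sqrt d)\text{ for all }j\}$. This cone typically contains the vector with entries $1+(g_j)_+$, so $\delta(C)\ge d/16$ for large $d$. Yet one coordinate equation forces $x=0$.

### 2.4. Contributions

- We reduce the kinematic formula to an estimate for a single hyperplane section, with no invariance assumption (Section 3).
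- We prove this estimate by stochastic localization, which gives the nearly optimal width (Section 4).
- We prove it again by a change of measure under much weaker hypotheses, and we show that the key hypothesis is necessary (Sections 5 and 6).
- We find the threshold for every convex cone of polynomials to have a member that vanishes at random Gaussian points. Ellipsoid fitting is one case (Section 7).

## 3. Slicing a cone with random hyperplanes

### 3.1. Reduction to polyhedral cones

A convex cone contains an increasing sequence of finitely generated cones whose union is dense in it. Its closure is the intersection of a decreasing sequence of polyhedral cones. Since $|\Pi_Kg|=\sup\{\langle g,x\rangle:x\in K,\ |x|\le1\}$, the statistical dimensions converge along both sequences. They also converge when we intersect the second sequence with a subspace.

Use the inner sequence for nontrivial intersection, and the outer sequence for the other two conclusions. At the cost of adding one to $W$, we may assume that $C$ is polyhedral and nontrivial.

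### 3.2. Slope and curvature

Let $K\ne\{0\}$ be a polyhedral cone. Put $\delta=\delta(K)$ and $f(y)=|\Pi_Ky|^2$. Then $\sqrt f=\operatorname{dist}(\cdot,K^\circ)$ is convex and 1-Lipschitz, and $\nabla f=2\Pi_K$. Off finitely many hyperplanes, $\Pi_K$ coincides near $y$ with a projector $J(y)$, whose range is the span of the smallest face containing $\Pi_Ky$.

Define the *slope* and the *curvature*
$$b=\langle a,\Pi_Kg\rangle,\qquad\kappa(t)=|J(g+ta)\,a|^2.$$
Isotropy gives $\mathbb Eb^2=\delta$. Almost surely, for all $t$,
$$f(g+ta)=f(g)+2bt+2\int_0^t(t-s)\kappa(s)\,ds.\tag{3.1}$$
The polar of $K\cap a^\perp$ is $K^\circ+\mathbb Ra$. Therefore
$$D(a):=\delta(K)-\delta(K\cap a^\perp)=\mathbb E_gD(a,g),\qquad D(a,g):=f(g)-\inf_tf(g+ta).$$

Here is the idea of the proof. The rank of $J$ is close to $\delta$. If $J(g+ta)$ carries little information about $a$, then $\kappa(t)\approx\delta$. Minimizing (3.1) gives $D(a,g)\approx b^2/\delta$, which has mean one.

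**Definition 3.1.** Let $L\ge1$ and $10L^2\le\Delta\le d$. Put $\sigma=\delta+\Delta$ and $t_0=4L\sqrt\delta/\sigma$. An isotropic row *slices $K$ regularly* if

- **(R1)** $\mathbb E[b^2;\ |b|>L\sqrt\delta]\le d^{-8}$;
- **(R2)** $\mathbb P\{\kappa(t)<\delta-\Delta\}\le d^{-10}$ for each $|t|\le t_0$;
- **(R3)** the average of $\mathbb E(\kappa(t)-\delta)_+$ over $|t|\le t_0$ is at most $\Delta/(256L^2)$.

### 3.3. One slice

**Lemma 3.2.** *Suppose that $a$ slices $K$ regularly.*

1. *There is a function $Z$ of $a$, with $0\le Z\le2L^2$ and $\mathbb EZ\ge1$, such that $D(a)\ge\delta Z/(\delta+2\Delta)$.*
2. *If $\delta\ge4\Delta$, there are functions $0\le Z'\le L^2$ and $R\ge0$ of $a$, with $\mathbb EZ'\le1$ and $\mathbb ER\le10d^{-2}$, such that $D(a)\le\delta Z'/(\delta-\Delta)+R$.*

*Proof.* Let $\bar b=b\,\mathbf 1\{|b|\le L\sqrt\delta\}$ and $X=\int_{-t_0}^{t_0}(\kappa-\delta)_+$. Taking $t=-\bar b/\sigma$ in (3.1) gives
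$$D(a,g)\ge(\bar b^2/\sigma-2t_0X)_+.$$
Let $Z$ be $(\delta+2\Delta)/\delta$ times the $g$-average of the right-hand side. Then $Z\le2L^2$. By (R3), $2t_0\mathbb EX\le\delta\Delta/(4\sigma^2)$. By (R1),
$$\mathbb E(\bar b^2/\sigma-2t_0X)\ge\frac\delta\sigma-\frac{\delta\Delta}{2\sigma^2}\ge\frac\delta{\delta+2\Delta}.$$
This proves the first claim.

For the second, let $X'=\int_{-t_0}^{t_0}(\delta-\Delta-\kappa)_+$. By (R2), $\mathbb EX'\le2t_0\delta d^{-10}\le8d^{-9}$. Hence the event $\mathcal G=\{b=\bar b,\ X'\le d^{-2}\}$ fails with probability at most $9d^{-7}$. On $\mathcal G$,
$$f(g+ta)-f(g)\ge(\delta-\Delta)t^2-2(|b|+d^{-2})|t|\qquad\text{for }|t|\le t_0.$$
The right-hand side is positive at $\pm t_0$, because $(\delta-\Delta)t_0\ge2.4L\sqrt\delta$. By convexity, the infimum over $t$ is attained in $[-t_0,t_0]$. Thus
$$D(a,g)\le\frac{(|b|+d^{-2})^2}{\delta-\Delta}\le\frac{\bar b^2}{\delta-\Delta}+4d^{-2}.$$
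Off $\mathcal G$, use $D(a,g)\le|g|^2$. Set $Z'=\mathbb E_g\bar b^2/\delta$ and $R=4d^{-2}+\mathbb E_g[|g|^2;\mathcal G^c]$. Cauchy–Schwarz bounds $\mathbb ER$. ∎

### 3.4. Many slices

**Proposition 3.3.** *Let $C$ be a nontrivial polyhedral cone with $\delta_0=\delta(C)$, and assume that $10L(\sqrt{\delta_0}+L)\le\Delta\le d$. Suppose that $a$ slices every nontrivial polyhedral subcone of $C$ regularly. Then the conclusions of Definition 2.1 hold with $W=20\Delta\log d$ and probability at least $1-1/d$.*

*Proof.* Let $\delta_i$ be the statistical dimension of $C\cap a_1^\perp\cap\dots\cap a_i^\perp$. We apply Lemma 3.2 to each row, conditionally on the earlier rows.

*Upper bound.* Put $V(s)=se^{s/(2\Delta)}$ and $\epsilon=L^2/(2\Delta)$. Then $\epsilon\le1/20$ and $\epsilon\delta_0\le\Delta$. For $0\le D\le\delta$,
$$V(\delta-D)\le V(\delta)\exp\Big(-\frac{D(\delta+2\Delta)}{2\Delta\delta}\Big).$$
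So one slice multiplies $V$ by at most $e^{-Z/(2\Delta)}$. The inequality $e^{-y}\le1-y+y^2/2$ bounds the mean of this factor by $e^{-(1-\epsilon)/(2\Delta)}$. It follows that
$$\mathbb EV(\delta_m)\le d\exp\Big(\frac{\delta_0-(1-\epsilon)m}{2\Delta}\Big).$$

If $m\ge\delta_0+W$, the right-hand side is at most $d^{-4}$. Then $\delta_m<1/2$, so the intersection is trivial, except with probability $2d^{-4}$. If $m\le\delta_0$, Markov's inequality gives $\delta_m\le\delta_0-m+W/2$, except with probability $2d^{-4}$. Monotonicity in $m$ extends the bound $\delta_m\le(\delta_0-m)_++W$ to every $m$.

*Lower bound.* We may assume that $m\le\delta_0-W$. Stop the process if $\delta_i$ falls below $4\Delta$. Until then, the weight $w_i=\delta_i/(\delta_i-\Delta)$ is at most $\min\{4/3,\ 1+2\Delta/\delta_i\}$. Using $e^y\le1+y+y^2$ on $[0,1]$, we find conditionally that
$$\mathbb Ee^{w_iZ_i'/\Delta}\le\exp\big(w_i(1+2L^2/\Delta)/\Delta\big).$$
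Apply the maximal inequality to the resulting supermartingale, and Markov's inequality to $\sum R_i$. Except with probability $d^{-2}+10/(d\Delta)$, every $j\le m$ up to the stopping time satisfies
$$\delta_0-\delta_j\le\sum_{i<j}w_i+2\Delta\log d+2\Delta.\tag{3.2}$$

On this event, we show by induction that $\delta_j\ge\delta_0-j-W/2$. If the claim holds for $i<j$, then $\delta_i\ge m-i+W/2$. So the process has not stopped, and $\sum_{i<j}1/\delta_i\le\log d$. Now (3.2) gives $\delta_0-\delta_j\le j+6\Delta\log d$, which closes the induction. In particular, $\delta_m>0$. ∎

## 4. Curvature from stochastic localization

This section proves Theorem I. The symbol $\Lambda$ denotes a fixed power of $\log d$ that may change from line to line. An event holds *overwhelmingly* if it fails with probability $O(d^{-30})$.

### 4.1. Preparation

In (M2), we may assume that the entries are bounded by $\Lambda$. To see this, choose $T$ of order $M\log d$ so that $\mathbb E[a_j^2;|a_j|>T]\le d^{-10}$. Enlarge $\{|a_j|>T\}$ to an event $E$ of probability $d^{-10}$. Then $\rho^2:=\mathbb E[a_j^2\mid E]\le T^2+1$. On $E$, replace $a_j$ by a variable with values $\pm\rho$ and the same conditional mean. The first two moments are preserved. Only $O(d)$ rows matter, so the matrix changes with probability $O(d^{-8})$.

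In (M3), rescale $\xi$ and $\zeta$ to have norm $\sqrt n$. This preserves the null space and isotropy.

In each model, $\|\langle a,u\rangle\|_q\le\Lambda$ for unit $u$ and $q\le100\log d$. Gaussian concentration gives $\||\Pi_Kg|\|_q\le c\sqrt{q\delta}$. Hence $\|b\|_q\le\Lambda\sqrt\delta$, and (R1) holds with $L$ a fixed power of $\log d$.

We use three known results.

**Fact 4.1.**

1. A log-concave law with covariance $\Gamma$ has Poincaré constant at most $c\|\Gamma\|\log d$ [Kla23].
2. Under a law with Poincaré constant $p^2$, a 1-Lipschitz function deviates from its mean by more than $up$ with probability at most $ce^{-u/c}$ [Led01, Ch. 3].
3. The same bound holds for convex 1-Lipschitz functions under a product law on $[-p,p]^d$ [Led01, Ch. 4].

### 4.2. A noisy observation of the row

Let $y_s=sa+B_s$, where $B$ is an independent standard Brownian motion. For $t>0$, the vector $y_{t^2}/t$ has the form $g+ta$. The conditional law of $a$ given the observation up to time $s$ is
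$$\nu_s(dx)\propto e^{\langle y_s,x\rangle-s|x|^2/2}\,\nu_0(dx).$$
Write $\mu_s$ and $\Gamma_s$ for its mean and covariance, and put
$$H_{u,s}=\int\langle x-\mu_s,u\rangle(x-\mu_s)(x-\mu_s)^T\,\nu_s(dx).$$
This is Eldan's stochastic localization [Eld13, LV17, EM22]. The process $\tilde B_s=y_s-\int_0^s\mu_r\,dr$ is a Brownian motion, and
$$d\mu_s=\Gamma_s\,d\tilde B_s,\qquad d\Gamma_s=\sum_iH_{e_i,s}\,d\tilde B_{i,s}-\Gamma_s^2\,ds.\tag{4.1}$$

Call a law *concentrated* if each nonnegative convex 1-Lipschitz function has standard deviation at most $\Lambda\psi$ and lies within $\Lambda\psi$ of its $L^2$ norm, except with probability $d^{-30}$.

**Lemma 4.2.** *The law $\nu_0$ is concentrated. There is a fixed power $\Lambda_0$ of $\log d$ such that, for $0<\tau\le(\Lambda_0\psi)^{-2}$, overwhelmingly $\nu_\tau$ is concentrated and*
$$\sup_{s\le\tau}\|\Gamma_s-I\|<\Lambda_0\psi\sqrt\tau.$$

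*Proof.* Stop when $\|\Gamma_s-I\|$ reaches $1$. In (M3), also stop when the $n\times n$ matrix $y_s$ reaches operator norm $1/8$. The latter overwhelmingly does not occur before time $\tau$, because $\sup_{s\le\tau}\|y_s\|\le\tau n+c\sqrt{\tau n}$ overwhelmingly.

Consider $\nu_s$ before the stopping time.

- In (M1), it is log-concave, so its Poincaré constant is at most $\Lambda$.
- In (M2), it is a product law on $[-\Lambda,\Lambda]^d$.
- In (M3), the pair $(\xi,\zeta)$ has density proportional to $\exp(\xi^Ty_s\zeta)$ on a product of spheres. The Ricci curvature is at least $1/2$, and the Hessian of the exponent has norm at most $2\|y_s\|\le1/4$. By the Bakry–Émery criterion [BGL14, Sec. 4.8], the pair has Poincaré constant at most $4$. Hence $\nu_s$ has Poincaré constant at most $cn$.

In each case $\nu_s$ is concentrated, by Fact 4.1.

We also have $\|H_{u,s}\|_F\le\Lambda\psi|u|$ before the stopping time. In (M2), this holds because $H_{u,s}$ is diagonal with entries bounded by $\Lambda|u_j|$. In the other models, write $H=H_{u,s}$ and let $p^2$ be the Poincaré constant. Then
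$$\|H\|_F^2=\operatorname{Cov}_{\nu_s}\big(\langle x,u\rangle,\ (x-\mu_s)^TH(x-\mu_s)\big)\le\sqrt2\,|u|\cdot\sqrt8\,p\,\|H\|_F.$$
By symmetry of the third-moment tensor, $u^T(\sum_iH_{e_i,s}^2)u=\|H_{u,s}\|_F^2$. So $\sum_iH_{e_i,s}^2\preceq v^2I$ with $v=\Lambda\psi$.

Let $N_s$ be the stopped martingale part of $\Gamma_s$. The Hessian of $\operatorname{tr}\exp$ at $N$ in a direction $H$ is at most $\operatorname{tr}(e^NH^2)$. By Itô's formula, $e^{-\theta^2v^2s/2}\operatorname{tr}e^{\theta N_s}$ is a supermartingale for each real $\theta$. Thus $\sup_{s\le\tau}\|N_s\|\le cv\sqrt{\tau\log d}$ overwhelmingly. The drift in (4.1) contributes at most $4\tau$. For a suitable $\Lambda_0$, the total is less than $\Lambda_0\psi\sqrt\tau\le1$. On this event the process does not stop before time $\tau$. ∎

The models are closed under $a\mapsto-a$, so it suffices to treat $t\ge0$ in the next arguments.

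**Lemma 4.3 (Comparison with a Gaussian row).** *For $|t|\le(\Lambda_0\psi)^{-1}$,*
$$\delta\le\mathbb Ef(g+ta)\le\delta+t^2\delta\,(1+\Lambda\psi|t|)+d^{-10}.$$

*Proof.* The lower bound is Jensen's inequality. For the upper bound, put $\tau=t^2$ and $\eta=\Lambda_0\psi t$. Since $\mu_0=0$, equation (4.1) gives
$$y_\tau=\int_0^\tau\big(I+(\tau-s)\Gamma_s\big)\,d\tilde B_s.$$
Set the integrand to zero once $\|\Gamma_s-I\|$ reaches $\eta$. Call the new integrand $Q_s$ and the new integral $\tilde y$. Overwhelmingly, $\tilde y=y_\tau$. Moreover, $Q_s^2\preceq q_s^2I$, where $q_s=1+(\tau-s)(1+\eta)$.

Let $B'$ be another independent Brownian motion. By Lévy's characterization,
$$\tilde y+\int_0^\tau(q_s^2I-Q_s^2)^{1/2}\,dB_s'$$
is a centered Gaussian vector with covariance $(\int_0^\tau q_s^2\,ds)I$. Its conditional mean given the observation process is $\tilde y$. Since $f$ is convex and 2-homogeneous,
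$$\mathbb Ef(\tilde y)\le\delta\int_0^\tau q_s^2\,ds\le\delta\tau\big(1+\tau(1+\eta)+2\tau^2\big).$$
Divide by $\tau$. On the event $\tilde y\ne y_\tau$, use $f(g+ta)\le|g+ta|^2$ and Cauchy–Schwarz. ∎

### 4.3. Proof of Theorem I

Take $\Delta=(\log d)^{c_1}\psi(\sqrt{\delta_0}+\psi)$, where $c_1$ is a large constant. For a nontrivial polyhedral cone $K\subset C$, we have $t_0\le4L/\sqrt\sigma$ and
$$\psi\sqrt\sigma\le2\Delta(\log d)^{-c_1/2},\qquad\psi t_0\le4L(\log d)^{-c_1/2}.\tag{4.2}$$
Thus Lemmas 4.2 and 4.3 apply for $|t|\le4t_0$. None of the powers $\Lambda$ below depends on $c_1$.

*Step 1: The rank of $J$.* Fix $|t|\le2t_0$. Put $v=ta$, $x=\Pi_K(g+v)$ and $k=\operatorname{rank}J(g+v)$. We claim that, overwhelmingly,
$$|k-\delta|\le\Lambda\sqrt\sigma.\tag{4.3}$$

For $j=0,1,2$, the variable $\sqrt{f(g+jv)}$ is 1-Lipschitz in $g$. Its average over $g$ is convex and $|jt|$-Lipschitz in $a$. So it lies within $\Lambda$ of its $L^2$ norm, overwhelmingly. Lemma 4.3 and the bound $t_0^2\delta\le16L^2$ give
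$$|f(g+jv)-\delta|\le\Lambda\sqrt\sigma.$$
By convexity,
$$f(g+v)-f(g)\le2\langle v,x\rangle\le f(g+2v)-f(g+v).$$
Therefore $|x|^2$ and $\langle g,x\rangle=|x|^2-\langle v,x\rangle$ both lie within $\Lambda\sqrt\sigma$ of $\delta$.

For fixed $v$ and $\lambda>-1$, the map $g\mapsto g+\lambda\Pi_K(g+v)$ is a bi-Lipschitz bijection with Jacobian $(1+\lambda)^k$. Changing variables in the Gaussian integral yields
$$\mathbb E_g\big[(1+\lambda)^k\exp(-\lambda\langle g,x\rangle-\lambda^2|x|^2/2)\big]=1.$$
Apply Markov's inequality with $\lambda=\pm\sigma^{-1/2}$, and use $\log(1+\lambda)\ge\lambda-\lambda^2$. Overwhelmingly, for both signs,
$$(\lambda-\lambda^2)k\le\lambda\langle g,x\rangle+\lambda^2|x|^2/2+30\log d.$$
These two inequalities imply (4.3).

*Step 2: The lower bound on curvature.* Condition on $g+ta$. This fixes $J=J(g+ta)$, and $a$ now has law $\nu_{t^2}$. On the event of Lemma 4.2, the conditional second moment of $|Ja|$ is at least
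$$\operatorname{tr}(J\Gamma_{t^2})\ge k(1-\Lambda_0\psi|t|).$$
The function $a\mapsto|Ja|$ is convex and 1-Lipschitz, and $\nu_{t^2}$ is concentrated. Together with (4.3), this shows that, overwhelmingly,
$$\kappa(t)\ge k-\Lambda\psi|t|k-\Lambda\psi\sqrt k\ge\delta-\Lambda\psi\sqrt\sigma.\tag{4.4}$$
In view of (4.2), condition (R2) holds.

*Step 3: The upper bound on curvature.* Take expectations in (3.1) at $t=\pm2t_0$, and add the results. Lemma 4.3 gives
$$\int_{-2t_0}^{2t_0}\frac{2t_0-|s|}{4t_0^2}\,\mathbb E(\kappa(s)-\delta)\,ds\le\Lambda\psi\delta t_0+d^{-10}t_0^{-2}\le\Lambda\psi\sqrt\sigma.$$
By (4.4), the negative part of $\kappa(s)-\delta$ has mean at most $\Lambda\psi\sqrt\sigma$. So the weighted integral of the positive part satisfies a bound of the same form. The weight is at least $1/(4t_0)$ on $[-t_0,t_0]$. By (4.2), condition (R3) holds when $c_1$ is large.

Proposition 3.3 completes the proof. ∎

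## 5. Curvature from a change of measure

For weaker row models, we use the main theorem of [ALMT14]. The law of $\operatorname{rank}J(g)$ is the sequence of intrinsic volumes of $K$, and [ALMT14, Thm. 6.1] implies that
$$\mathbb P\{|\operatorname{rank}J(g)-\delta|\ge\lambda\}\le8\exp\Big(\frac{-\lambda^2}{8(\delta+\lambda)}\Big).\tag{5.1}$$

**Lemma 5.1.** *For every nontrivial polyhedral cone, every real $t$ and $0<\varepsilon\le1$,*
$$\mathbb P\big\{|\kappa(t)-\delta|>2\varepsilon d,\ |a|^2\le2d\big\}\le e^{t^2d}\big(\omega(\varepsilon)+8e^{-\varepsilon^2d/16}\big)^{1/2}.$$

*Proof.* At $t=0$, the projector is independent of $a$. By (5.1), the probability is then at most $\omega(\varepsilon)+8e^{-\varepsilon^2d/16}$. Given $a$, the law of $g+ta$ has a density with respect to the law of $g$, with second moment $e^{t^2|a|^2}\le e^{2t^2d}$. Apply Cauchy–Schwarz. ∎

### 5.1. Proof of Theorem III

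We may assume that $\gamma\le1/2$. As in Section 4.1, condition (R1) holds with $L$ a power of $\log d$. Put $\varepsilon=d^{-\gamma/2}$. The moment hypothesis gives
$$\omega(\varepsilon)+8e^{-\varepsilon^2d/16}\le\exp(-d^{c_2})$$
for large $d$, where $c_2=c_2(\beta,\gamma)>0$. The same bound controls $\mathbb P\{|a|^2>2d\}$.

Take $\Delta=d^{1-c_3}$ with $0<c_3<\min\{c_2,\gamma/2\}$. Then $t_0^2d\le16L^2d^{c_3}$. By Lemma 5.1, for each $|t|\le t_0$ we have $|\kappa(t)-\delta|\le2d^{1-\gamma/2}$, except with superpolynomially small probability. Since $\kappa(t)\le|a|^2$, both (R2) and (R3) follow. Apply Proposition 3.3. ∎

### 5.2. Proof of Theorem IV(a)

*Step 1: One slice.* Fix $\eta>0$. All limits in this step are uniform over polyhedral cones with $\delta\ge\eta d$.

Fix $T$. By Lemma 5.1, $(\kappa(t)-\delta)/d\to0$ in probability, uniformly for $|t|\le T/\sqrt d$. This quantity is bounded on the event $|a|^2\le2d$, whose probability tends to one. Therefore (3.1) gives
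$$\sup_{|t|\le T/\sqr d}\big|f(g+ta)-f(g)-2bt-\delta t^2\big|\to0$$
in probability. The variable $b/\sqrt d$ is tight and $T$ is arbitrary, so convexity yields
$$D(a,g)-b^2/\delta\to0\quad\text{in probability.}\tag{5.2}$$
By (U) and Gaussian concentration, $b^2/\delta$ is asymptotically uniformly integrable. It has mean one. Hence, for large $R$ and then large $d$,
$$\mathbb E\min\{D(a),R\}\ge\mathbb E\min\{D(a,g),R\}\ge1-\eta.\tag{5.3}$$

*Step 2: The first implication.* Take $\eta$ small in comparison with $\varepsilon$. Apply (5.3) and the martingale law of large numbers to the first $\lceil\delta(C)+\varepsilon d/3\rceil$ rows. With probability tending to one, they leave a cone $K$ with $\delta(K)\le\eta d$. At least $m'=\lceil\varepsilon d/2\rceil$ rows remain. We may assume that $K\neq\{0\}$.

Replace each remaining row by $a_i'=a_i\mathbf 1\{|a_i|^2\le2d\}$. Isotropy and (U) give a constant $p_0>0$ such that $\mathbb P\{|\langle a',u\rangle|\ge1/2\}\ge p_0$ for all unit $u$ and large $d$. Put $h=(m')^{-1/2}\sum_i\epsilon_ia_i'$, with independent random signs $\epsilon_i$. Mendelson's small-ball inequality [Men15], in the form of [Tro15, Prop. 5.1], gives
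$$\inf_{x\in K,\ |x|=1}\Big(\sum_i\langle a_i',x\rangle^2\Big)^{1/2}\ge\frac{p_0\sqrt{m'}}4-2\,\mathbb E|\Pi_Kh|-\frac u4\tag{5.4}$$
with probability at least $1-e^{-u^2/2}$.

To bound the expectation, note that $\mathbb Ef(h)\le\mathbb Ef(g+h)$, and add the terms of $h$ one at a time. By Taylor's formula and the symmetry of $\epsilon_i$, the $i$th term increases the expectation by
$$\frac2{m'}\int_0^1(1-s)\,\mathbb E|J(y_{i,s})a_i'|^2\,ds.$$
Here $y_{i,s}$ is $g$, plus the earlier terms, plus $s$ times the $i$th term.

The last summand has squared norm at most $4/\varepsilon$. Condition (Q) and the change of measure from Lemma 5.1 therefore give
$$\mathbb E|J(y_{i,s})a_i'|^2\le\mathbb E\operatorname{tr}J(y_{i,s})+o(d).$$
Gaussian integration by parts shows that
$$\mathbb E\operatorname{tr}J(y_{i,s})=\mathbb E\langle g,\Pi_Ky_{i,s}\rangle\le\mathbb E\big[|\Pi_Kg|\,|y_{i,s}|\big]\le\sqrt{2d\,\delta(K)}.$$
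Thus $\mathbb Ef(h)\le3\sqrt\eta\,d+o(d)$. For small $\eta$ and $u=p_0\sqrt{m'}/2$, the right-hand side of (5.4) is positive. The intersection is then trivial.

*Step 3: The second implication.* Let $x$ and $x'$ be the projections of $g$ onto $K$ and $K\cap a^\perp$. Then $D(a,g)\ge|x-x'|^2$ and $\nabla_gD(a,g)=2(x-x')$. Hence $\sqrt{D(a,g)}$ is 1-Lipschitz in $g$.

Gaussian concentration now has two consequences for large $R$. On $\{D(a)\le R\}$, the quantity $\mathbb E_gD(a,g)^2$ is bounded in terms of $R$. On $\{D(a)>R\}$, we have $\mathbb P_g\{D(a,g)>R/2\}\ge1/2$. Combining these with (5.2), applied with $\eta=\varepsilon/2$, gives
$$\mathbb E[D(a);\ D(a)\le R]\le1+o(1),\qquad\mathbb P\{D(a)>R\}\le4/R+o(1).$$

Process the rows in order, and discard any row that would lower the statistical dimension by more than $R$. By the martingale law of large numbers, with probability tending to one, the dimension stays above $\varepsilon d/2$ and at most $5d/R$ rows are discarded. Take $R\ge5/\varepsilon$. ∎

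## 6. Necessity of concentration

We prove Theorem IV(b). Suppose that (Q) fails. Along a subsequence, there are projectors $P$ with $\operatorname{rank}P/d\to\alpha$ for which $|Pa|^2/|a|^2$ converges in law to a nonconstant variable $S$. By Scheffé's lemma, $|a|^2/d\to1$ in $L^1$. So $\mathbb ES=\alpha$, and $0<\alpha<1$.

Put $N=I+P$ and $h(s)=4s/(1+3s)$. Strict concavity gives
$$h_1:=\mathbb Eh(S)<h(\alpha)=:h_0.$$
For a unit vector $u$ in the range of $P$ and $0<\rho<1$, consider the convex cone
$$C_u=\{Nz:\langle u,z\rangle\ge\rho|z|\}.$$
By rotational invariance, $\delta(C_u)$ does not depend on $u$. Let $E_m$ project onto the span of $Na_1,\dots,Na_m$. Then
$$C_u\cap\operatorname{null}(A)\ne\{0\}\quad\Longleftrightarrow\quad|E_mu|^2\le1-\rho^2.\tag{6.1}$$

Take $m=\lfloor pd\rfloor$. Let $q_i$ be the Gram–Schmidt vectors of the $Na_i$, with $q_i=0$ when $Na_i$ depends linearly on its predecessors. Isotropy gives $\mathbb E|E_{i-1}Na_i|^2\le4m$, while $|Na_i|\ge|a_i|$. Hence $q_i$ lies within mean distance $c\sqrt p+o(1)$ of $Na_i/|Na_i|$. Moreover,
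$$\frac{|PNa_i|^2}{|Na_i|^2}=h\Big(\frac{|Pa_i|^2}{|a_i|^2}\Big).$$

Draw $u$ uniformly from the unit sphere of the range of $P$. Then, in probability,
$$|E_mu|^2=\frac1{\operatorname{rank}P}\sum_i|Pq_i|^2+o(1).$$
By Markov's inequality and the law of large numbers, with probability at least $2/3$,
$$\Big||E_mu|^2-\frac p\alpha h_1\Big|\le\frac{c\,p^{3/2}}\alpha.\tag{6.2}$$
For Gaussian rows, the same argument gives (6.2) with $h_0$ in place of $h_1$.

Choose $h_1<h'<h''<h_0$, take $p$ small, and set $1-\rho^2=ph''/\alpha$. By (6.1) and (6.2), $\lfloor pd\rfloor$ Gaussian rows give a trivial intersection with probability at least $2/3$. Theorem I then forces $\delta(C_u)\le pd+o(d)$.

Now take $\lfloor p'd\rfloor$ copies of $a$, where $p'=ph''/h'>p$. By (6.1) and (6.2), the intersection is nontrivial with probability at least $2/3$, on average over $u$ and hence for some fixed $u$. This contradicts the assumed implication with $\varepsilon=(p'-p)/2$. ∎

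## 7. Application: Polynomials that vanish at random points

Fix $\ell\ge1$. Let $\mathcal P$ be the space of polynomials of degree at most $\ell$ on $\mathbb R^n$, with the Gaussian $L^2$ inner product, and put $d=\dim\mathcal P$.

**Corollary 7.1.** *There is $c=c(\ell)>0$ with the following property for large $n$. Let $C\subset\mathcal P$ be any convex cone, and draw $m$ independent standard normal points. With probability at least $1-2/d$, some nonzero member of $C$ vanishes at all the points if $m\le\delta(C)-d^{1-c}$, and none does if $m\ge\delta(C)+d^{1-c}$.*

*Proof.* Let $a(\xi)$ list the orthonormal Hermite polynomials of degree at most $\ell$, and let $a_-(\xi)$ list those of degree less than $\ell$. The row $a(\xi)$ is isotropic. For $p_w=\langle w,a(\cdot)\rangle$, we have $\sum_j\|\partial_jp_w\|_2^2\le\ell|w|^2$. Hence
$$|\nabla p_w(\xi)|^2\le\ell|w|^2|a_-(\xi)|^2.$$
Use this with $w=Pa(\xi)$. The Gaussian Poincaré inequality and hypercontractivity give
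$$\operatorname{Var}|Pa|^2\le4\ell\,\mathbb E\big[|a|^2|a_-|^2\big]\le c_\ell\,d^2/n.$$
Hypercontractivity then supplies the hypotheses of Theorem III, with $\beta=\ell$ and $\gamma=1/(2\ell)$. ∎

For example, take $C=\{\xi^TS\xi-t:S\succeq0,\ t\in\mathbb R\}$. Up to scaling, this cone is isometric to the product of the semidefinite cone with a line, so $\delta(C)=n(n+1)/4+1$. For $m\ge n$, a nonzero member that vanishes at the points almost surely has $t>0$. A centered, possibly degenerate, ellipsoid therefore passes through $m$ Gaussian points precisely up to the threshold $n^2/4+O(n^{2-c})$.

The constant $1/4$ is known. It was conjectured in [SPW13] and established in 2026 [MW26, dlCPTX26, KS26], following the approximate result of [BM23]. Corollary 7.1 treats every degree and every convex constraint on the polynomial, with a power saving in the width.

## 8. Related work

### 8.1. Universality

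Donoho & Tanner [DT09] documented universality experimentally. Bayati, Lelarge & Montanari [BLM15] proved it for $\ell_1$ minimization with independent entries. The closest general theorem is due to Oymak & Tropp [OT18]. It assumes independent symmetric entries with more than four moments and a statistical dimension proportional to $d$, and it locates the transition up to relative error $o(1)$. Their success bound also covers nonconvex sets, which ours does not.

Abbasi, Salehi & Hassibi [ASH19] put forward a universality principle for independent rows with dependent entries. Their result is asymptotic and places structural conditions on the regularizer. Universality for empirical risk minimization has been studied under a Gaussian approximation of marginals [MS22]. To our knowledge, no earlier result locates the transition for all convex cones with dependent entries, or gives a nearly optimal width for all convex cones with non-Gaussian entries.

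### 8.2. Methods

The small-ball method [Men15, Tro15] handles very general rows without identifying the constant. Small-ball assumptions alone do not give bounds in terms of Gaussian width [FXZT26]. Condition (Q) is familiar from the Marchenko–Pastur theorem [BZ08, Yas16].

Tracking a potential one row at a time is reminiscent of Srivastava & Vershynin [SV13]. The control of the covariance in Lemma 4.2 is a standard argument in stochastic localization [Eld13, LV17]. The Gaussian completion in Lemma 4.3 is a device of Maurey, used in this context by Eldan & Lehec [EL14]. The change of variables in Section 4.3 is a shifted form of the conic Steiner formula [MT14].

### 8.3. Commentary

We have not optimized the exponents, and we do not treat the intersection of two general cones. Sampling the rows of a fixed orthonormal basis violates (Q), so such ensembles lie outside our results. Their analysis uses incoherence between the basis and the particular problem, as in [DSL22].
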